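\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{regprin}[theorem]{Regeneration principle}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
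\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SO}{SO}

\title{Regeneration of holomorphic discs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mongardi and Pacienza proved a regeneration principle for uniruled divisors on projective irreducible holomorphic symplectic manifolds. We show that, in dimension at least four and for $b_2\geq5$, arbitrary holomorphic discs can be regenerated: every disc is a uniform limit of rational curves ruling divisors on nearby polarized deformations. It follows that, on a Baire-generic polarized manifold, the rational curves ruling divisors satisfy Runge's approximation theorem. In particular, a single irreducible such curve approximates any finite collection of points and jets.
\end{abstract}

\subjclass[2020]{14J42, 14H45, 32E30.}
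\keywords{Rational curves, irreducible holomorphic symplectic manifolds, Runge approximation.}

\maketitle

\section{Introduction}

Rational curves on a projective $K3$ surface are rigid, yet there are always infinitely many of them \cite{BT,LL,CGL}. Their union is dense in the classical topology on a Baire-generic surface \cite{CL}, and their tangent directions are Zariski dense on an elliptic one \cite{Bal}. The same questions arise for irreducible holomorphic symplectic (IHS) manifolds, that is, simply connected compact K\"ahler manifolds whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. In dimension $2n$ the counterparts of rigid rational curves are the rational curves which cover a divisor. They move with only $2n-2$ parameters. \emph{Throughout the paper $2n\geq4$.}

Building on \cite{CMP} and on the technique of \cite{CGL}, Mongardi and Pacienza \cite{MP} proved that a prime uniruled divisor in the central fibre of a projective family is a component of a limit of uniruled divisors of the other fibres. They assume an existence hypothesis for rational curves on the central fibre, which they verify for the $K3^{[n]}$ and generalized Kummer types. One of their applications \cite[Theorem 1.6]{MP} is that two points on a very general polarized manifold of $K3^{[n]}$ type can be approximated by a chain of at most $2n$ rational curves. Beri, Mongardi and Pacienza \cite{BMP} later used regeneration to produce infinitely many uniruled divisors on many manifolds of these two types, including all those of Picard rank at least two.

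We show that the object to be regenerated need not be rational, or even algebraic. Any holomorphic disc will do, and no existence hypothesis is needed.

\begin{definition}
Let $X$ be a projective IHS manifold. A \emph{ruling curve} is a morphism $u\colon\PP^1\to X$, birational onto its image, lying on an irreducible component of $\Hom(\PP^1,X)$ whose members sweep out a divisor. A \emph{Runge set} is a nonempty compact set $K\subset\C\subset\PP^1$ with connected complement, for instance a finite union of disjoint closed discs. We say that $X$ has the \emph{Runge property} if every holomorphic map from a neighbourhood of a Runge set $K$ to $X$ is a uniform limit on $K$ of ruling curves.
\end{definition}

Our main result is the following. Distances are measured in any metric on the total space.

\begin{regprin}\label{regprin}
Let $(X_0,H)$ be a polarized IHS manifold with $b_2\geq5$, and let $\sX\to B$ be its local universal polarized deformation. Let $f$ be a holomorphic map from a neighbourhood of a Runge set $K$ to $X_0$, and let $\varepsilon>0$. Then, for all $t$ in a dense open subset of a neighbourhood of $0\in B$, the fibre $X_t$ contains a ruling curve $u$ with
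\[
\operatorname{dist}(u(z),f(z))<\varepsilon\qquad\text{for all }z\in K.
\]
\end{regprin}

The first application is that, for most manifolds, no deformation is necessary.

\begin{theorem}\label{thm:generic}
Let $\sM$ be an irreducible component of the moduli space of polarized IHS manifolds with $b_2\geq5$. The manifolds in a dense $G_\delta$ subset of $\sM$ have the Runge property.
\end{theorem}

Algebraic approximation of this kind is usually associated with rationally connected varieties, see \cite{DGX}. Here it holds although the rational curves involved lie in countably many divisors. It allows us to replace the chain of $2n$ curves of \cite{MP} by one curve, and the two points by any finite collection of jets.

\begin{corollary}\label{cor:jets}
Let $z_1,\dots,z_r\in\C$ be distinct, and let $J_kX$ be the space of $k$-jets of parametrized curves in $X$.
\begin{enumerate}
\item If $X$ has the Runge property, the $k$-jets at $z_1,\dots,z_r$ of ruling curves are dense in $(J_kX)^r$ in the classical topology. In particular, for each $\varepsilon>0$ there is a ruling curve meeting every ball of radius $\varepsilon$.
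\item Let $\sM$ be as in Theorem \ref{thm:generic}. For $X$ outside a countable union of proper subvarieties of $\sM$, these jets are Zariski dense in $(J_kX)^r$.
\end{enumerate}
\end{corollary}

The curves are first constructed on fibred manifolds.

\begin{theorem}\label{thm:fibred}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration of a projective IHS manifold. Assume that
\begin{enumerate}
\item[(F1)] the critical locus of $\pi$ has codimension at least two in $X$;
\item[(F2)] $\pi$ is not isotrivial and its very general fibre is a simple abelian variety;
\item[(F3)] some prime uniruled divisor $D\subset X$ dominates $\PP^n$.
\end{enumerate}
Then $X$ has the Runge property. For a given map and a given accuracy, the approximating curves can be chosen with bounded degree over $\PP^n$ and arbitrarily large degree in $X$.
\end{theorem}

The proof approximates $f$ by a section of $\pi$ over a rational curve in $\PP^n$, allowing simple poles in the exponential coordinates of the fibres. A rational curve from $D$ is attached at each pole. After smoothing, fibrewise multiplication by a large integer turns the result into a rational curve in $X$. This works when the residues are suitable periods of $\sigma$ and the section has no excess deformations.

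Several ingredients have well-known ancestors. Twisting a fibration and multiplying in its fibres is the method of Bogomolov and Tschinkel \cite{BT}, which Chen and Lewis \cite{CL} combined with deformation and a Baire argument. Removing obstructions by attaching curves goes back to the combs of Koll\'ar, Miyaoka and Mori, see \cite{GHS}. Gournay \cite{Gou} proved a Runge theorem by grafting spheres, assuming that these exist in almost all directions. The chains of Section \ref{s:reg} follow \cite{LL,CGL,MP}.

Passing from Theorem \ref{thm:fibred} to arbitrary deformation types uses three results on Lagrangian fibrations from recent preprints \cite{EM,OAa,OAb,KOS,KV}, stated in Section \ref{s:reg}. We have not been able to decide whether \emph{every} projective IHS manifold has the Runge property. The exceptional set in Theorem \ref{thm:generic} is only shown to be meagre, whereas \cite[Theorem 1.6]{MP} is stated outside countably many subvarieties.

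\section{Approximations}\label{s:approx}

In this section we prove Theorem \ref{thm:fibred}. We begin with some standard facts, which are also used in Section \ref{s:reg}.

\begin{lemma}[cf.\ \cite{AV15,CMP}]\label{lem:ruling}
Let $D$ be a prime uniruled divisor in a projective IHS manifold $X$. There are a $\PP^1$-bundle $\sC\to S$ over a smooth variety of dimension $2n-2$, whose fibres we call \emph{general rulings}, and a birational morphism $\sC\to D$ with the following properties.
\begin{enumerate}
\item Small deformations in $X$ of general rulings are general rulings.
\item Wherever a general ruling $R$ is immersed, $\sC\to X$ is an immersion whose tangent hyperplane is the $\sigma$-orthogonal of $\dot R$.
\end{enumerate}
Every ruling curve is a limit of general rulings of some divisor.
\end{lemma}

\begin{proof}
On a resolution of $D$ the form $\sigma$ has generic rank $2n-2$ and comes from the maximal rationally connected quotient. The fibres of this quotient are therefore curves, and only one rational curve in $D$ passes through a very general point. Since $X$ is not uniruled, this gives (1), after shrinking $S$, and the last assertion. We may also assume that $\sigma|_{\sC}$ is the pull-back of a symplectic form on $S$. The kernel of the differential of $\sC\to X$ is then tangent to the fibres, which gives (2).
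\end{proof}

\begin{remark}\label{rem:count}
Let $C^0$ be a stable map of genus zero to a complex manifold $\sY$. Every component of its deformation space has dimension at least $\dim\sY-3-K_{\sY}\cdot C^0$.

Suppose that $\sY$ is a family over a smooth germ $(P,0)$, and let $Z$ be an analytic germ of deformations of $C^0$, with projection $p\colon Z\to P$. Choose an immersed point of $C^0$ and a hypersurface transversal to $C^0$ there, and let $\mathrm{ev}$ send a curve to its point on this hypersurface. Assume that
\begin{itemize}
\item all components of $Z$ have dimension at least $2n-2+\dim P$;
\item $\dim p^{-1}(0)\leq 2n-2$, and $(p,\mathrm{ev})$ is finite.
\end{itemize}
Then $p$ is open, by Remmert's open mapping theorem. Moreover, the curves in each component of each nearby fibre sweep out a set of dimension at least $2n-1$ near the chosen point.
\end{remark}

We use two facts about holomorphic maps defined near a Runge set, see \cite{For}. They can be perturbed off a closed analytic subset of codimension two. Also, if $p$ is a submersion, small perturbations of $p\circ f$ lift to small perturbations of $f$. A \emph{neighbourhood} of a locally injective curve in $X$ means a manifold, mapping locally biholomorphically to $X$, to which the curve lifts injectively.

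\subsection*{Translations and multiplications}
Let $\pi$ and $D$ be as in Theorem \ref{thm:fibred}. Write $T$ and $\Omega$ for the tangent and cotangent bundles of $\PP^n$, and $X^\circ$ for the locus where $\pi$ is submersive. As $\pi$ is equidimensional, the complement of $\pi(X^\circ)$ has codimension at least two.

Hamiltonian flows define a holomorphic fibrewise action $(x,\xi)\mapsto x+\xi$ of $\Omega$ on $X$. It is infinitesimally free and transitive on the fibres of $X^\circ$. For a smooth map $s$ to $X$ and a section $\xi$ of $(\pi s)^*\Omega$,
\begin{equation}\label{eq:transl}
(s+\xi)^*\sigma=s^*\sigma+d\langle d(\pi s),\xi\rangle .
\end{equation}
Over the regular values, the stabilizers form a local system $\Lambda\cong H_1(X_b,\Z)$ of closed $1$-forms. Its group of coinvariants is finite, by the invariant cycle theorem and $H^1(X,\Q)=0$.

Fix a multisection $\Gamma$ of degree $d$. Let $B_0\subset\PP^n$ be the complement of a hypersurface such that $\pi$ is smooth and $\Gamma$ is \'etale over $B_0$. For $N\equiv1\bmod d$ put
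\[
\mu_N(x)=x+\frac{N-1}{d}\sum_{x'\in\Gamma_{\pi(x)}}(x-x').
\]
This is a rational self-map of $X$, and $\mu_N(x+\xi)=\mu_N(x)+N\xi$. Over a ball $V\subset B_0$ choose a section $o$ with $\sum(o-x')=0$. It is fixed by every $\mu_N$. It is also Lagrangian: by \eqref{eq:transl}, $d$ times $o^*\sigma$ is the trace of $\sigma|_\Gamma$, a holomorphic $2$-form on $\PP^n$. Using $o$ as origin we get
\[
\pi^{-1}(V)=T^*V/\Lambda,\qquad \sigma=d\theta,\qquad \mu_N(b,y)=(b,Ny),
\]
where $\theta$ is the tautological $1$-form.

Let $F_b\subset\Lambda_\C$ consist of the elements whose associated $1$-form vanishes at $b$, so that $\Lambda_\C=F_b\oplus\overline{F_b}$. The derivative at $b$ of $\varphi\in F_b$ is a symmetric bilinear form $c(\varphi,\cdot,\cdot)$ on $T_b$. The polarization identifies $F_b$ with $T_b$. Under this identification $c$ is totally symmetric, and $v\mapsto c(\cdot,v,\cdot)$ is the differential of the period map \cite{DM}.

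The period map of a non-isotrivial Lagrangian fibration is generically finite \cite[Theorem 1]{Bak}. A prime divisor in a simple abelian variety is ample, so its Gauss map is dominant. We can therefore choose a general point $p_*\in D$, a ball $V$ around $\pi(p_*)$ and a neighbourhood $D_*\cong V\times(\text{ball})$ of $p_*$ in $D$ as follows. We lift $D_*$ to $T^*V$, where it has a reduced equation $h(b,y)=0$. For all $b\in V$:
\begin{enumerate}
\item[(G1)] $c(\cdot,v,\cdot)\neq0$ for all nonzero $v\in T_b$;
\item[(G2)] the Gauss map $y\mapsto[\vartheta]$, where $\vartheta=\partial_yh\in T_b$, is a local isomorphism from the fibre $D_{*,b}$ to $\PP(T_b)$.
\end{enumerate}
Let $R_*$ be the general ruling through $p_*$, and let $d_R>0$ be its degree over $\PP^n$.

\begin{lemma}\label{lem:twist}
There are an integer $m_0>0$ and a neighbourhood $\sN$ of $R_*$ with the following property. For every $a$ in the group
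\[
\fa=\Big\{\frac{m_0}{2\pi i}\int_\delta\sigma\ :\ \delta\in H_2(X,\Z)\Big\}
\]
there is a symplectic deformation $(\sN_s,\sigma_s)$ of $\sN$ over $\PP^n$, for small $s\in\C$, such that
\begin{enumerate}
\item it is trivial on a neighbourhood of $p_*$ which does not depend on $a$;
\item the period of $\sigma_s$ on the class of $R_*$ is $-2\pi i\,as$;
\item for $s=1/N$ with $N\equiv1\bmod d$, there is a meromorphic map $\sN_s\dashrightarrow X$ over $\PP^n$ which equals $\mu_N$ near $p_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma\subset\PP^1$ be the part of $R_*$ over $B_0$, with $p_*$ removed, and let $Y=X\times_{\PP^n}\Sigma$. The image of $Y$ in $X$ has dimension $n+1$, so $\sigma$ pulls back to a nonzero holomorphic form on a compactification of $Y$. Its class in $H^2(Y,\C)$ is thus nonzero. The transcendental Hodge structure of $X$ is irreducible, so it injects into $H^2(Y,\Q)$. Hence $\sigma$ has the same periods on $H_2(Y,\Q)$ as on $H_2(X,\Q)$.

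Modulo classes in the fibres, which have period zero, $H_2(Y,\Z)$ is $H_1(\Sigma,\Lambda)$. An element $\kappa$ of this group is a graph in $\Sigma$ with edges $I$ labelled by sections $\kappa_I$ of $\Lambda$. Its $2$-cycle is the union of the strips $\{x+r\kappa_I:x\in I,\ 0\leq r\leq1\}$. For suitable $m_0$, every element of $2\pi i\,\fa$ is the period of such a $\kappa$. Since $\fa$ is finitely generated, one graph suffices.

Complete this graph to a triangulation of $\PP^1$, with zero labels on the new edges and $p_*$ inside a face. Then $\kappa$ is a \v Cech cocycle of closed $1$-forms for a covering of $\sN$ by neighbourhoods of the faces. Reglue these by the translations $s\kappa_I$, shrinking $\sN$ slightly. The class of $R_*$ in the result is represented by the faces and the strips of width $s\kappa_I$. Its period is therefore $\pm s$ times that of $\kappa$, and the choice of the sign of $\kappa$ gives (2). If $s=1/N$, the maps $\mu_N$ on the pieces agree because $Ns\kappa_I\in\Lambda$.
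\end{proof}

The group $\fa$ spans $\C$ over $\R$, since the real and imaginary parts of $\sigma$ are independent in cohomology. We shrink $D_*$ so that the rulings through its points are general and lie in $\sN$.

\subsection*{Teeth}
For $\lambda\in\Lambda_\C$ put $h_\lambda(b)=h(b,\lambda(b))$, where defined. If $(b,\lambda(b))\in D_*$ and $\varphi\in F_b$, then at $b$
\begin{equation}\label{eq:dh}
dh_{\lambda+\varphi}=dh_\lambda+c(\varphi,\vartheta,\cdot).
\end{equation}
Let $\gamma\colon U\to V$ be a holomorphic disc, and write $g=h_\lambda\circ\gamma$. The set
\[
\sT_\C=\{(z,\lambda)\in U\times\Lambda_\C:(\gamma(z),\lambda(\gamma(z)))\in D_*\}
\]
is an affine bundle over $U\times_VD_*$, hence a connected manifold of dimension $2n$. The points with $\lambda\in\Lambda_\R$ form a real analytic section of this bundle. A \emph{tooth} is a point $\tau=(z,\lambda)$ of this section with $g'(z)\neq0$. Near a tooth, $\sT_\C\to\Lambda_\C$ is a local isomorphism. So a holomorphic function on $\sT_\C$ which vanishes on a nonempty open set of teeth is zero.

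\begin{lemma}\label{lem:teeth}
There is a nonempty open set of \emph{good} $2$-jets of immersed curves in $V$ with the following property. If $\gamma$ has a good $2$-jet at some point, then teeth exist, and for every nonempty open set $\sT$ of teeth:
\begin{enumerate}
\item if a holomorphic section $w$ of $\gamma^*T$ satisfies $dh_\lambda(w(z))=0$ on $\sT$, then $w=0$;
\item if $P$ is a holomorphic differential operator of order at most two along $\gamma$, without constant term and with symbol $v\otimes v$, and if $\Res_zP(\log h_\lambda)\,dz=0$ on $\sT$, then $v$ is tangent to $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(b,\gamma',\gamma'')$, with $\gamma'\ne0$, good if there are $\lambda_1,\dots,\lambda_{n-1}\in\Lambda_\C$ with $(b,\lambda_i(b))\in D_*$ such that
\[
\text{the }dh_{\lambda_i}\text{ form a basis of }(\gamma')^\perp,\qquad c(\cdot,\vartheta_i,\gamma')\neq0,\qquad g_i''\neq0 .
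\]
This is an open condition, because by \eqref{eq:dh} the equations $g=g'=0$ are submersive in $\lambda$ at $\lambda_i$.

To find a good jet, fix $b$ and $\gamma'\neq0$. Consider all $\lambda$ with $g=g'=0$ and $c(\cdot,\vartheta,\gamma')\neq0$, and suppose that all their $dh_\lambda$ kill a vector $v$. By \eqref{eq:dh}, $c(\cdot,\vartheta,v)$ is proportional to $c(\cdot,\vartheta,\gamma')$ for general $\vartheta$ in the image of the Gauss map. By (G2) they are linearly dependent for all $\vartheta$. Two symmetric matrices whose values on every vector are dependent are themselves dependent. So $v\in\C\gamma'$ by (G1). We can thus choose $\lambda_i$ satisfying the first two conditions. The third holds for general $\gamma''$, as $g_i''=dh_{\lambda_i}(\gamma'')+\text{const}$.

Next we show that teeth exist over each $z$. Let $b=\gamma(z)$ and let $\iota\colon\Omega_b\to\overline{F_b}$ be the inverse of evaluation. The real $\lambda$ with value $y$ is $\iota(y)+\overline{\iota(y)}$, and for it
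\[
g'=dh_{\iota(y)}(\gamma')+c\big(\overline{\iota(y)},\vartheta,\gamma'\big).
\]
If this vanished on $D_{*,b}$, applying $\bar\partial$ would give $\overline{\iota(T_yD_{*,b})}=\ker c(\cdot,\vartheta,\gamma')$ for general $y$. The right side is holomorphic in $y$. The left side is antiholomorphic, and it is not constant by (G2) and $n\geq2$. This is a contradiction.

In (1), the identity extends to $\sT_\C$. By \eqref{eq:dh} and (G2) we get $c(\cdot,w,\cdot)=0$, so $w=0$. In (2), put $m(z)=dh_\lambda(v(z))$. Then $P(\log h_\lambda)=Ph_\lambda/g-m^2/g^2$, so
\[
(g')^3\Res_zP(\log h_\lambda)\,dz=(g')^2Ph_\lambda-2mm'g'+m^2g''.
\]
The right side is holomorphic on $\sT_\C$, hence zero. Evaluating at the $\lambda_i$ gives $dh_{\lambda_i}(v)=0$ wherever the jet of $\gamma$ is good. Thus $v$ is tangent to $\gamma$ on an open set, and so everywhere.
\end{proof}

\subsection*{Sections with poles}
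Let $K$ be a Runge set and let $f$ be a holomorphic map from a neighbourhood of $K$ to $X$.

\begin{lemma}\label{lem:base}
There are an immersion $\gamma\colon\PP^1\to\PP^n$, birational onto its image and of degree greater than $d_R$, and a smooth lift $u_0\colon\PP^1\to X^\circ$ of $\gamma$, such that
\begin{enumerate}
\item $u_0$ is holomorphic near $K$ and arbitrarily close to $f$ on $K$;
\item $\gamma$ has a good $2$-jet at a point of $\C\setminus K$;
\item $a_*:=\frac1{2\pi i}\int u_0^*\sigma$ belongs to $\fa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $K$ to a finite union $K'$ of disjoint closed Jordan domains, which we shrink slightly when needed. By (F1) we may assume $f(K')\subset X^\circ$. Take two more disjoint closed discs $K_1,K_2$. Map $K_1$ onto a general line minus a small disc in $B_0$. By Zariski's theorem, loops in $K_1$ then generate $\pi_1(B_0)$. Map $K_2$ to a curve with a good jet.

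By Runge's theorem there is a morphism $\gamma\colon\PP^1\to\PP^n$ which approximates these two maps and $\pi\circ f$. After a small general projective transformation, its image lies in $\pi(X^\circ)$ and $\gamma(\infty)\in B_0$. Lift $\gamma$ holomorphically over $K'$, close to $f$. Lift it also over small discs around the remaining points outside $\gamma^{-1}(B_0)$. As the smooth fibres are connected, these lifts extend continuously over $\C$. A loop around $\infty$ then has a class $\delta\in\Lambda$.

The obstruction to extending the given lifts over all of $\PP^1$ is the image of $\delta$ in the coinvariants of $\Lambda$ along the remaining part of $\PP^1$. That part contains the loops in $K_1$, so the group is finite. Compose $\gamma$ and its lift with $z\mapsto z+\eta z^m$, where $\eta\neq0$ is tiny and $m\geq2$ is divisible by the order of this group. This changes the maps very little on $K'\cup K_1\cup K_2$ and replaces $\delta$ by $m\delta$. We obtain a global lift.

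A second such composition makes the homology class of the lift divisible by $m_0$ and the degree large. Since $n\geq2$, a small general perturbation of $\gamma$ is an immersion, birational onto its image. The lift follows the perturbation because $\pi|_{X^\circ}$ is submersive.
\end{proof}

Fix a disc $U\subset\C\setminus K$ around the good jet, and a small ball $\sT$ of teeth over $U$. A \emph{configuration} is a finite formal sum $x=\sum a_j\tau_j$ with $a_j\in\C$ and $\tau_j=(z_j,\lambda_j)\in\sT$. Write $h_j=h_{\lambda_j}$. We call $x$ \emph{solvable} if there is a section $\xi$ of $\gamma^*\Omega$, smooth apart from the polar parts $a_j\,d\log h_j$ at the $z_j$, such that $u=u_0+\xi$ is holomorphic outside the $z_j$. Such a $\xi$ is unique, as $\gamma^*\Omega$ is negative.

Suppose that $x$ is solvable and the $z_j$ are distinct. Take a neighbourhood of $u$ outside small discs around the $z_j$, and neighbourhoods of the holomorphic discs $u-a_j\,d\log h_j$. Glue them along annuli by the symplectic translations $a_j\,d\log h_j$. This gives a symplectic manifold $W$ in which $u$ becomes a compact smooth rational curve. We put $\sE=u^*T_W$.

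\begin{proposition}\label{prop:poles}
There is a solvable configuration $\sum_{j=1}^ka_j\tau_j$, with $k\geq1$, distinct $z_j$ and $a_j\in\fa\setminus\{0\}$, such that $\xi$ is arbitrarily small on $K$ and
\[
\sE\cong\sO(2)\oplus\sO^{2n-2}\oplus\sO(-2).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the obstruction.}
Let $\sJ$ be the bundle of $1$-jets of closed $1$-forms on $\PP^n$. It is an extension of $\Omega$ by $\operatorname{Sym}^2\Omega$. Its dual consists of the operators of order at most two without constant term. The bundle $\sJ$ acts on the space of $1$-jets of local Lagrangian sections of $X^\circ$, infinitesimally freely and transitively on the fibres over $\PP^n$.

This space is an affine bundle over $X^\circ$, so $u_0$ has a smooth lift to it. Locally the lift is a holomorphic one plus a smooth section $\hat\xi_0$ of $\gamma^*\sJ$. Let $\omega$ be the canonical bundle of $\PP^1$. For $P\in H^0(\gamma^*\sJ^\vee\otimes\omega)$ the $2$-form $d\langle P,\hat\xi_0\rangle$ is globally defined. Set
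\[
\Theta_x(P)=\sum_ja_j\Res_{z_j}P(\log h_j)-\frac1{2\pi i}\int_{\PP^1}d\langle P,\hat\xi_0\rangle .
\]
By Serre duality, $x$ is solvable if and only if $\Theta_x$ vanishes on the subspace $E=H^0(\gamma^*T\otimes\omega)$. By \eqref{eq:transl}, the equation for $d\gamma\in E$ reads $\sum a_j=a_*$.

If $x$ is solvable, $\Theta_x(P)$ depends only on the symbol of $P$. Every symbol occurs, since $H^1(\gamma^*T\otimes\omega)=0$. We thus obtain a quadratic form $Q_x(v)=\Theta_x(v\otimes v)$ on $G=H^0(\gamma^*T(-1))$.

Suppose also that the $z_j$ are distinct. Lift $\xi$ to a section $\hat\xi$ of $\gamma^*\sJ$, smooth apart from the $1$-jets of the $a_j\,d\log h_j$. This defines a smooth Lagrangian splitting of
\[
0\to\gamma^*\Omega\to\sE\to\gamma^*T\to0 ,
\]
and $\bar\partial(\hat\xi_0+\hat\xi)$ represents the extension class. By Stokes' theorem, the connecting map $G\to H^1(\gamma^*\Omega(-1))=G^\vee$ is a nonzero constant times $Q_x$. Hence
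\begin{equation}\label{eq:ker}
H^0(\sE(-1))\cong\ker Q_x .
\end{equation}

\emph{Step 2: approximation.}
Split $\gamma^*\Omega$ into line bundles and trivialize them over $\C$, so that sections regular at $\infty$ tend to zero there. For a tooth $\tau=(z,\lambda)$ let $r(\tau)=dh_\lambda/g'(z)$ be the residue of $d\log h_\lambda$. Define
\[
\Phi_1(\tau)=\big(w\mapsto\Res_z\langle w,d\log h_\lambda\rangle\big)\in E^\vee,\qquad
\Phi_2(\tau)=\Big(\zeta\mapsto\frac{r(\tau)}{\zeta-z}\Big)\in A,
\]
where $A$ is the closure of the polynomial maps in $C^0(K,\C^n)$. Extend both linearly to configurations. By Liouville's theorem, $\xi|_K-\Phi_2(x)$ is the same element of $A$ for all solvable $x$.

Let $E_0^\vee\subset E^\vee$ be the annihilator of $d\gamma$. We claim that the differences of values of $(\Phi_1,\Phi_2)$ on $\sT$ span a dense subspace of $E_0^\vee\times A$. A continuous functional is given by some $w_0\,dz\in E$ and a vector measure $\nu$ on $K$. Its value on $\tau$ is $dh_\lambda(w(z))/g'(z)$, where
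\[
w(z)=w_0(z)+\int_K\frac{d\nu(\zeta)}{\zeta-z}.
\]
If this value is a constant $c_0$, Lemma \ref{lem:teeth}(1) gives $w=c_0\gamma'$ on $U$, and so on the connected set $\C\setminus K$. The integral therefore extends to an entire function vanishing at infinity, and is zero. Thus $\nu$ kills $A$ and $w_0=c_0\gamma'$. The claim follows from the Hahn--Banach theorem.

Since $E_0^\vee$ has finite dimension, we can prescribe the first coordinate exactly and the second approximately. Starting from $a_*\tau_0$, with any $\tau_0\in\sT$, we obtain a solvable configuration $x_1$ for which $\xi$ is as small as we wish on $K$.

\emph{Step 3: rigidity.}
Choose a solvable $x_2$ for which $Q_{x_2}$ has maximal rank. Let $v\in\ker Q_{x_2}$, and let $P$ have symbol $v\otimes v$. Then $Q_x(v)=0$ for every solvable $x$. Otherwise $(1-\eta)Q_{x_2}+\eta Q_x$ would have larger rank for small $\eta\neq0$.

So the functional $x\mapsto\sum a_j\Res_{z_j}P(\log h_j)$ vanishes on $\ker\Phi_1$, and is therefore given by an element $w\in E$. Lemma \ref{lem:teeth}(2), applied to $P-w$, shows that $v$ is tangent to $\gamma$. As $\gamma$ is an immersion, $v\in H^0(T_{\PP^1}(-1))$. Thus $\dim\ker Q_{x_2}\leq2$. For small general $\eta$, the configuration $x_3=(1-\eta)x_1+\eta x_2$ satisfies both open conditions
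\begin{equation}\label{eq:open}
\xi\text{ is small on }K,\qquad\dim\ker Q_x\leq2 .
\end{equation}

\emph{Step 4: residues in $\fa$.}
Let $\Phi(\tau)$ be the pair formed by $\Phi_2(\tau)$ and the functional $P\mapsto\Res_zP(\log h_\lambda)$. It is a smooth function of $\tau$. Since $\sT$ is connected and $\fa$ spans $\C$ over $\R$, the vector $\Phi(x_3-a_*\tau_0)$ is a limit of finite sums
\[
L(v)=\sum_i a_i'\,d\Phi_{\tau_i'}(v_i),
\]
with $a'_i\in\fa\setminus\{0\}$ and real tangent vectors $v_i$.

By Step 2 we may add terms so that the $E_0^\vee$-component of the linear map $L$ is surjective. Splitting each term in two, we may assume $dz(v_i)\neq0$. Moving the $\tau'_i$ slightly, we may assume that they and $\tau_0$ lie over distinct points of $U$. A small correction of $v$ makes the $E_0^\vee$-component of $L(v)$ equal to $\Phi_1(x_3-a_*\tau_0)$. For a large integer $m$ consider
\[
x=a_*\tau_0+\sum_i ma_i'\big([\tau_i'+v_i/m]-[\tau_i']\big),
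\]
where the displacements are taken in coordinates on $\sT$. As a function of $v$, the vector $\Phi(x-a_*\tau_0)$ converges to $L(v)$ in $C^1$ on bounded sets. By the implicit function theorem, a small change of $v$ makes $x$ solvable, and \eqref{eq:open} still holds. The coefficients lie in $\fa$ and the points $z_j$ are distinct. We omit $\tau_0$ if $a_*=0$.

Finally $\sE$ is self-dual, contains $T_{\PP^1}=\sO(2)$, and has $h^0(\sE(-1))\leq2$ by \eqref{eq:ker}. This determines its splitting type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibred}]
Take the configuration of Proposition \ref{prop:poles}, with teeth $(z_j,\lambda_j^0)$. We approximate $u=u_0+\xi$ by ruling curves, uniformly on compact subsets of $\PP^1\setminus\{z_1,\dots,z_k\}$.

\emph{Step 1: a degeneration.}
Let $R_j$ be the ruling through $p_j=(\gamma(z_j),\lambda_j^0(\gamma(z_j)))$. Identify the normal space of the graph of $\lambda_j^0$ with $\Omega$. By Lemma \ref{lem:ruling}(2), the normal component of $\dot R_j$ at $p_j$ is a nonzero multiple of $dh_j$.

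We construct a manifold $\sY$, with a map to $\PP^n$, over the parameters
\[
(t,\ s_0,\dots,s_k,\ \lambda_1,\dots,\lambda_k)\in\C\times\C^{k+1}\times\Lambda_\C^k
\]
near $(0,0,\lambda^0)$. It has the following pieces.
\begin{itemize}
\item The main piece is a constant family. Its fibre is a neighbourhood of $u$ outside small discs around $z_1,\dots,z_k$ and one more point $z_0\in U$.
\item A neighbourhood of the disc at $z_0$ is glued back by the translation $s_0\,d\log h_0$, where $h_0$ is a local function such that $h_0\circ\gamma$ has a simple zero at $z_0$.
\item For $j\geq1$, take a thin neighbourhood of $R_j$ in the family $\sN_{s_j}$ attached to $a_j$ by Lemma \ref{lem:twist}. Blow up $\{t=0,\ y=\lambda_j(b)\}$ near $p_j$. The blow-up has a chart $(b,\chi)$ with $y=\lambda_j(b)+t\chi$. Glue this chart to the main piece, along an annulus around $z_j$, by $(b,\chi)\mapsto(b,\lambda_j(b)+\chi)$.
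\end{itemize}

In the $j$-th chart the curve $u$ lies in $t=0$ and has the form $\chi=a_j\,d\log h_j+(\text{holomorphic})$. It therefore extends over $z_j$. There it meets the strict transform $N_j$ of $\{t=0\}$ transversally, at the point $[dh_j]$ of the exceptional divisor. The strict transform of $R_j$ lies in $N_j$ and crosses the exceptional divisor transversally at the same point. We obtain a stable map $C^0=u\cup R_1\cup\dots\cup R_k$ of genus zero to $\sY$.

Consider $\sigma^n$, times the volume form of the parameters, on the main piece. On the $j$-th piece it becomes $t^{-n}\sigma_{s_j}^n$ times that form. The centre of the blow-up has codimension $n+1$, so $K_\sY=-n\sum N_j$. Since $N_j\cdot u=1$ and $N_j\cdot R_j=-1$, we get $K_\sY\cdot C^0=0$.

\emph{Step 2: periods.}
For a deformation $C$ of $C^0$ and $j\geq1$ put $\alpha_j(C)=\frac1{2\pi i}\oint\chi\cdot db$, the integral being taken around the $j$-th annulus. These are holomorphic functions, and $\alpha_j(C^0)=a_j$. We claim that
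\begin{equation}\label{eq:stokes}
t\,\alpha_j=a_js_j\quad(j\geq1),\qquad s_0+\sum_j\alpha_j=\sum_ja_j .
\end{equation}
The part of $C$ inside the $j$-th loop maps holomorphically to $\sN_{s_j}$, so $\sigma_{s_j}$ vanishes on it. Closed up by a small disc near $p_j$, it represents the class of $R_j$. Its period is $-\oint\theta=-2\pi i\,t\alpha_j$, because $\lambda_j$ is closed. Lemma \ref{lem:twist}(2) gives the first relation.

The part of $C$ outside all $k+1$ loops is a holomorphic curve in $X$, close to $u$. By Stokes' theorem the sum of the integrals of $\theta$ over these loops is independent of $C$. The loop at $z_0$ contributes $2\pi i\,s_0$, which gives the second relation.

Let $Z$ be defined in the deformation space of $C^0$ by the $k$ equations $\alpha_j=a_j$. By \eqref{eq:stokes}, on $Z$ we have $s_0=0$ and $s_1=\dots=s_k=t$. Let $P$ be the space of the parameters $(t,\lambda)$. Every component of $Z$ has dimension at least
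\[
\dim\sY-3-k=2n-2+\dim P .
\]

\emph{Step 3: the central fibre.}
Let $C\in Z$ lie over $(0,\lambda^0)$. No node is smoothed, because its two branches lie in different components of $\{t=0\}$. The component deforming $R_j$ is a general ruling of $D$. The node therefore lies over a point of $\{h_j=0\}$, in the direction $[dh_j]$. So the main component has polar part $\alpha_j\,d\log h_j=a_j\,d\log h_j$. It is thus a deformation of $u$ in $W$, and it determines $C$.

The normal bundle of $u$ in $W$ is $\sO^{2n-2}\oplus\sO(-2)$. Its sections form a space of dimension $2n-2$, and evaluation at a point is injective on this space. Hence Remark \ref{rem:count} applies, with a chosen point in the main piece. For all $(t,\lambda)$ near $(0,\lambda^0)$ we obtain curves $C$ close to $C^0$ which sweep out a set of dimension at least $2n-1$ there.

\emph{Step 4: back to $X$.}
Choose the $\lambda_j$ in $\Lambda_\Q$. Then take $t=1/N$ with $N$ large, $N\equiv1\bmod d$ and $(N-1)\lambda_j\in\Lambda$. We have
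\[
\mu_N(b,\lambda_j(b)+t\chi)=(b,\lambda_j(b)+\chi)\quad\text{in }X.
\]
So the maps of Lemma \ref{lem:twist}(3) and the natural map on the main piece glue to a meromorphic map from this fibre of $\sY$ to $X$. Restrict it to the component of $C$ which meets the main piece. This gives morphisms $u_N\colon\PP^1\to X$. Suitably parametrized, they converge to $u$ away from $z_1,\dots,z_k$ as $(t,\lambda)\to(0,\lambda^0)$.

The image cycle of $C$ in $\PP^n$ is close to that of $C^0$. The latter contains $\gamma(\PP^1)$ with multiplicity one, since $\deg\gamma>d_R$. Hence $u_N$ is birational onto its image, and its degree over $\PP^n$ is at most $\deg\gamma+kd_R$. As $X$ is not uniruled, Step 3 shows that $u_N$ is a ruling curve for general $C$. Finally, $u$ has infinite area near the pole $z_1$, so the degree of $u_N$ in $X$ tends to infinity.
\end{proof}

\section{Regenerations}\label{s:reg}

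We denote by $q$ the Beauville--Bogomolov--Fujiki form. We use the following results on a projective IHS manifold $X$.
\begin{enumerate}
\item[(a)] If $b_2\geq5$, there is a constant $c_1$, depending only on the deformation type, such that the K\"ahler cone equals the positive cone whenever $\NS(X)$ has no class with $-c_1\leq q<0$ \cite{AV15,AV20}.
\item[(b)] A nonzero nef isotropic line bundle is semiample and defines a Lagrangian fibration \cite{EM,OAa}.
\item[(c)] The normal base of a Lagrangian fibration is $\PP^n$ \cite{OAb}.
\item[(d)] A Lagrangian fibration over $\PP^n$ has no multiple fibres in codimension one \cite{KOS,KV}.
\item[(e)] Suppose that the fibre over a general point of a component of the discriminant is reduced. Then its components are uniruled. It either has normal crossings, or has a connected singular locus along which it is transversally a cusp, a tacnode or an ordinary triple point \cite[Theorems 1.3, 1.4 and Proposition 2.2]{HO}.
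\item[(f)] The real variation of Hodge structure on $H^1$ of the smooth fibres is irreducible (Voisin, see \cite{Bak}).
\end{enumerate}

Call $X$ \emph{special} if it has Picard rank two and two distinct Lagrangian fibrations over $\PP^n$, both satisfying (F1)--(F3). Let $\sX\to B$ be as in the Regeneration principle \ref{regprin}.

\begin{proposition}\label{prop:special}
The points $t$ for which $X_t$ is special are dense in $B$.
\end{proposition}

\begin{proof}
We may take $H$ primitive. Put $\delta=q(H)$. Fix a point of $B$ and a nonzero real isotropic class $\eta$ of type $(1,1)$ there. By Meyer's theorem the isotropic quadric has a rational point, so its rational points are dense. Choose distinct primitive integral isotropic classes $e$ whose rays tend to that of $\eta$, with $m=q(e,H)>0$. Then $m\to\infty$, and the Hodge loci of these classes come arbitrarily close to the given point.

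Let $X$ be a very general member of such a locus, with $m$ large. Then $\NS(X)_\Q=\langle e,H\rangle$. The transcendental Hodge structure $T_{\rm tr}$ has rank at least three and Hodge group $\SO(T_{\rm tr})$. We show that $X$ is special.

\emph{The two fibrations.} Complete $H$ to a basis $H,w$ of $\NS(X)$ and write $e=aH+kw$ with $a,k$ coprime. From $q(e)=0$ we get $k\mid\delta$. So every integral class is $xe+yH$ with $x,y\in\frac1\delta\Z$, and its square is $y(2xm+y\delta)$. If this lies in $[-c_1,0)$, then $x\neq0$ and both factors have absolute value at most $c_1\delta$. This bounds $m$. By (a), for large $m$ both isotropic rays are nef. By (b) and (c) they define fibrations $\pi,\pi'$ over $\PP^n$. By symmetry it suffices to treat $\pi$, which we take to correspond to $e$.

\emph{Conditions \textup{(F1)} and \textup{(F3)}.} A prime divisor $D$ which does not dominate $\PP^n$ has $q(D,e)=0$, so its class is proportional to $e$. It is then numerically trivial on the fibres, and hence is the full preimage of a prime divisor. By (d) this preimage is reduced, so $\pi$ is submersive at the general point of $D$. This proves (F1). The discriminant of $\pi'$ contains a divisor, since the monodromy has no invariants. By (e) its preimage is uniruled. Its class is not proportional to $e$, which proves (F3).

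\emph{Local monodromy.} The local monodromies around the components of the discriminant of $\pi$ generate the monodromy group on $H^1(X_b)$. In the normal crossing case of (e) they are unipotent. In the other cases, the vanishing cycle sequence embeds their non-unipotent part in $H^1$ of the Milnor fibre of a cusp, a tacnode or an ordinary triple point. There the eigenvalues other than $1$ are two conjugate roots of unity of order $6$, $4$ or $3$, each simple. Thus a local monodromy has at most two eigenvalues different from $1$, counted with multiplicity, and none equals $-1$.

In particular it cannot permute cyclically $r\geq2$ direct summands of dimension at least two. Indeed, its spectrum on their sum would be invariant under the $r$-th roots of unity. This forces $r=2$ and the eigenvalues $1,1,-1,-1$.

\emph{Condition \textup{(F2)}.} Suppose that $\pi$ is isotrivial. For a nontrivial local monodromy $\rho$, the image of $\rho-1$ is an elliptic curve in $X_b$ with complex multiplication. These curves generate $X_b$, so the Hodge group of $X_b$ is a torus. We now argue as in \cite{vGV}. There is a dominant rational map $B'\times X_b\dashrightarrow X$ with $B'$ smooth and projective. As $\sigma$ is nondegenerate and vanishes on the fibres, it has a nonzero component in $H^1(B')\otimes H^1(X_b)$. So $T_{\rm tr}\otimes H^1(X_b)$ has a nonzero Hodge substructure of level at most one. But the Hodge group of $T_{\rm tr}\oplus H^1(X_b)$ is the product of the semisimple group $\SO(T_{\rm tr})$ and a torus. Every nonzero substructure is therefore of the form $T_{\rm tr}\otimes H'$ and has level three, a contradiction. By \cite{Bak} the period map is generically finite.

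For very general $b$, the monodromy permutes the isotypic factors of $X_b$. We have seen that its generators fix each of them. By (f), $X_b$ is isogenous to a power $A^r$ of a simple abelian variety. Locally the variation splits orthogonally into $r$ isogenous factors, and accordingly $T_b\cong F_b=W_1\oplus\dots\oplus W_r$. For each $v$ the form $c(\cdot,v,\cdot)$ is block diagonal, and it vanishes as soon as one diagonal block does. If $r\geq2$ and $v\in W_1$, the symmetry of $c$ gives $c(W_2,v,W_2)=0$. The differential of the period map then kills $W_1$, which is impossible. So $r=1$.
\end{proof}

\begin{proposition}\label{prop:deform}
Let $X=X_{t_0}$ be special, let $u$ be a ruling curve on $X$, and let $K$ be a Runge set and $\varepsilon>0$. For all $t\in B$ close enough to $t_0$, there is a ruling curve on $X_t$ which is $\varepsilon$-close to $u$ on $K$.
\end{proposition}

\begin{proof}
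We may assume that $u$ is a general ruling of a divisor $D_0$. Choose integral classes $e,e'$ on the rays of $\pi,\pi'$ such that $e+e'$ is a multiple of $H$. For a curve class $\beta$ put $\ell(\beta)=\beta\cdot(e'-e)$. Then $\ell(\beta)=0$ exactly when $\beta$ is dual to a multiple of $H$. For a prime uniruled divisor $D_i$, let $\ell_i$ be the value of $\ell$ on its general rulings.

\emph{Step 1: a chain.}
A \emph{crossing} of two uniruled divisors is a pair of pointed general rulings $R,\tilde R$, one of each, which meet at the marked points with $\sigma(\dot R,\dot{\tilde R})\neq0$. By Lemma \ref{lem:ruling}(2), each curve is then transversal to the branch of the other divisor. So the crossings form a variety which is \'etale over both spaces of rulings. We call its irreducible components \emph{links}.

Apply Theorem \ref{thm:fibred} to small discs transversal to given uniruled divisors at given general points. We obtain a new divisor which has crossings with them near those points. Its value of $\ell$ can be made arbitrarily large using $\pi$, and arbitrarily negative using $\pi'$.

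In this way choose $D_1\neq D_0$ and a link $Y_{01}$ which contains a crossing near a general point of $u$ outside $K$. Then choose divisors $D_\pm$ with
\[
\pm(\ell_0+\ell_1+\ell_\pm)>0,
\]
together with links $Y_{1\pm}$ and $Y_{\pm0}$ whose images in $X$ are not contained in $D_0\cap D_1$. For either sign, the three links have distinct images.

Concatenate copies of the words $D_0D_1D_+$ and $D_0D_1D_-$ so that the total value of $\ell$ is zero. Start from a general ruling close to $u$ and follow the links. Each link dominates both spaces of rulings, so we obtain a chain $C^0$ of general rulings whose nodes are crossings. The two nodes on an inner component are distinct, because the two links have distinct images. The first component is close to $u$ and its node lies outside $K$. The class of $C^0$ is dual to a positive multiple of $H$.

\emph{Step 2: the nodes cannot be smoothed in $X$.}
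Near a node, a deformation of $C^0$ in $X$ is a map from $\{xy=\eta\}$. In local coordinates on $X$ it is the restriction of a map $\varphi_1(x)+\varphi_2(y)$ of the bidisc, with the $\varphi_i$ close to the two branches. This map pulls $\sigma$ back to $\psi\,dx\wedge dy$. As the node is a crossing, $\psi(0,0)$ is bounded away from zero. The integral of a local primitive of $\sigma$ over the vanishing cycle is
\[
\pm2\pi i\,\eta\,\big(\psi(0,0)+O(\eta)\big).
\]
By Stokes' theorem it also equals, up to sign, the period of $\sigma$ on the part of the chain on one side of the node. That period is zero. Hence $\eta=0$.

By Lemma \ref{lem:ruling}(1), every deformation of $C^0$ in $X$ is therefore a chain of general rulings. By transversality it is determined by its first component. These deformations thus have dimension $2n-2$, and the map $\mathrm{ev}$ of Remark \ref{rem:count}, taken at a general point of the first component, is finite on them.

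\emph{Step 3: deformation.}
As in \cite{CMP}, consider the deformations of $C^0$ in the full Kuranishi family of $X$, whose base has dimension $\dim B+1$. Every component has dimension at least $2n-2+\dim B$. They all lie over the Hodge locus of the class of $C^0$, which is the germ of $B$ at $t_0$. So Remark \ref{rem:count} applies with $P=B$.

For all $t$ near $t_0$ we obtain stable maps to $X_t$ close to $C^0$. The component containing $K$ is close to $u$ on $K$ and moves in a family sweeping out a divisor. It is birational onto its image: otherwise, moving the branch points of the cover would give a positive-dimensional fibre of the finite map $(p,\mathrm{ev})$. For a general member of the family, this component is the required ruling curve.
\end{proof}

\begin{proof}[Proof of the Regeneration principle \ref{regprin}]
Let $O$ be an open set in the space $C^0(K,\sX)$ of continuous maps, with the uniform topology. Let $B_O$ be the set of $t\in B$ such that $O$ contains a map to $X_t$ which is holomorphic near $K$. It is open, because $\sX\to B$ is a submersion. Let $G_O\subset B_O$ be the interior of the set of $t$ such that $O$ contains the restriction of a ruling curve of $X_t$.

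By Theorem \ref{thm:fibred} and Proposition \ref{prop:deform}, $G_O$ contains every special point of $B_O$. By Proposition \ref{prop:special},
\begin{equation}\label{eq:dense}
G_O\text{ is open and dense in }B_O .
\end{equation}
Take for $O$ the open ball of radius $\varepsilon$ around $f$. Then $B_O$ is a neighbourhood of $0$, and \eqref{eq:dense} is the assertion.
\end{proof}

\section{Applications}\label{s:app}

It remains to deduce the statements about a fixed manifold.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The space $\sM$ is covered by countably many finite quotients of bases $B$ as above, so we may work on one of them. It suffices to test the Runge property on finite unions of disjoint closed polygons with rational vertices, since every Runge set has a basis of neighbourhoods of this form.

For each such $K$, choose a countable basis of open sets $O$ of $C^0(K,\sX)$. By \eqref{eq:dense}, each $B_O\setminus G_O$ is nowhere dense. Let $t$ lie outside the closures of these countably many sets. If a map to $X_t$ is holomorphic near $K$ and belongs to a basic set $O$, then $t\in B_O$, and so $t\in G_O$. Hence $O$ contains a ruling curve of $X_t$. Thus $X_t$ has the Runge property, and Baire's theorem concludes the proof.
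\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jets}]
For (1), represent the given jets by holomorphic maps on small disjoint discs around the $z_i$. Approximate these maps by a ruling curve and apply Cauchy's estimates. For the last assertion, take as points a finite $\varepsilon/2$-net of $X$.

For (2), choose a countable algebraically closed field $k_0\subset\C$ which contains the $z_i$ and over which $\sM$ is defined. The points lying on no proper $k_0$-subvariety of $\sM$ form one orbit of $\operatorname{Aut}(\C/k_0)$. This orbit is residual, so by Theorem \ref{thm:generic} it contains a manifold satisfying (1). Zariski density of the jets of ruling curves is preserved by field automorphisms, so it holds on the whole orbit.
\end{proof}

\end{document}
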